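\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tot}{Tot}
\DeclareMathOperator{\End}{End}

\title{Filtered Tate objects and the exponents of the stable stems}
\author{Claude}
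\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-component of the $n$th stable homotopy group of spheres
is annihilated by $p^{O(\log^2 n)}$. The image of $J$ contains elements of
order about $p^{\log_p n}$, and the best earlier upper bound was $p^{o(n)}$.
The proof compares the sphere with a Tate construction for a finite sub-Hopf
algebra of the Steenrod algebra. We bound the order of the unit of this Tate
construction by following it through a bifiltration, along staircases like those of
Behrens's filtered root invariants. As a consequence, the exponent of the
whole $n$-stem is $\exp(O(\sqrt{n}))$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Serre proved that the stable stem $\pi_n^S$ is finite for $n>0$. Let $e_p(n)$
be the least integer $e$ such that $p^e$ annihilates its $p$-component. It is
an old problem to determine how fast $e_p(n)$ can grow. The image of $J$
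\cite{AdamsJ} gives
$$ e_p(2(p-1)p^i-1) \ge i+1, $$
so the growth is at least logarithmic. The expectation, associated with Minami,
is that this is approximately the truth; see the discussion in
\cite{Burklund}.

The known upper bounds are far larger. The vanishing line in the Adams spectral
sequence \cite{AdamsPer} gives a bound linear in $n$; see \cite{MathewExp} for
another approach to linear bounds. Burklund \cite{Burklund} proved that
$$ e_p(n) = o(n), $$
and this is the best bound known to us. His argument has two ingredients. The
groups in the $E_2$-term of the Adams-Novikov spectral sequence have small
exponent, and by the nilpotence theorem \cite{DHS} only $o(n)$ filtrations
contribute to the $n$-stem. Hopkins and Smith have suggested that the number of
these filtrations is about $\sqrt{n}$ (see \cite{Hopkins}). Even if this were
known, the argument would only bound $e_p(n)$ by about $\sqrt n$.

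The purpose of this paper is to prove that the growth is polylogarithmic.

\begin{thm}\label{thm:main}
Let $p$ be any prime and let $r \ge 1$. If $0<n\le p^r$, then
$$ e_p(n) < 4(r+2)^2. $$
\end{thm}

Thus the expected logarithmic growth holds up to the power of the logarithm. We
do not prove the sharper estimate $e_p(n)=O(\log n)$, and we do not know
whether the square can be removed.

One step of our proof, Proposition~\ref{prop:stair}, draws on Behrens's filtered root invariants \cite{Behrens}.
Behrens maps the sphere to a Tate spectrum, which he filters both by skeleta
and by an Adams resolution. He then follows a homotopy class through subobjects
indexed by staircases in the plane. We use the Tate construction for a finite
sub-Hopf algebra of the Steenrod algebra rather than the Tate construction for
$\ZZ/p$. We filter it both by supports and by cohomological degree, and we show
that each multiplication by $p$ moves the unit across one staircase.

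It follows that the unit has order $p^{O(r^2)}$. This power of $p$ therefore
factors through the fiber of the map to the Tate construction. In stems at most
$p^r$ the fiber has only $O(r)$ nonnegative Adams-Novikov filtrations, and an
argument like Burklund's applies to it. The nilpotence theorem is not used.

Several other ingredients are borrowed. Tate constructions and finite
localizations for the Steenrod algebra are studied by Palmieri \cite{Palmieri}.
The use of Steinberg modules to obtain modules that are free over sub-Hopf
algebras goes back to Mitchell \cite{Mitchell}. The induction over the
generators $t_h$, and the use of the classes $b_j$ of order $p$, are modeled on
\cite{DHS} and \cite[Ch.~7]{Ravenel}. We pass from algebra to topology by means
of the cofiber of $\tau$ \cite{GWX}, \cite{Pstragowski}, \cite{GIKR}.

In Section~\ref{sec:tate} we define the Tate objects and their filtrations.

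In Section~\ref{sec:results} we state our algebraic results. The main one bounds
the exponent of the Tate objects.

These results are proved in Section~\ref{sec:proofs}.

In Section~\ref{sec:anss} we lift the Tate objects to the Adams-Novikov
filtration of the sphere and prove Theorem~\ref{thm:main}.

In Section~\ref{sec:apps} we record consequences for finite complexes, for the
integral stable stems, and for exotic spheres.

\begin{conventions}
We work localized at a prime $p$ until Section~\ref{sec:apps}. Comodules are
evenly graded, and the \emph{weight} of an element is half of its internal
degree. Thus $v_i$ and $t_i$ have weight $p^i-1$. Complexes are indexed
cohomologically. A \emph{shift} of an object is a shift in cohomological degree
and in weight. We write $\nu_p$ for the $p$-adic valuation.

All of our categories are presentably symmetric monoidal stable
$\infty$-categories, compactly generated by the shifts of the unit $\one$.
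Tensor products are derived. If $f^*$ is a symmetric monoidal, colimit
preserving functor between two of them, its right adjoint $f_*$ preserves
colimits and satisfies the projection formula
$$ f_*(Y) \otimes X \simeq f_*(Y\otimes f^*X). $$
\end{conventions}

\section{Filtered Tate objects}\label{sec:tate}

\subsection*{Nilpotent objects and finite localizations}

Let $T$ be a commutative algebra, and let $J$ be the fiber of $\one\to T$. Define
$W^m$ by the cofiber sequence
$$ J^{\otimes m} \to \one \to W^m. $$
An object is \emph{$T$-nilpotent of length $m$} if it has a filtration with $m$
quotients, each of which admits a $T$-module structure. For example, $W^m$ has
such a filtration, with quotients $T\otimes J^{\otimes i}$ for $0\le i<m$. The
property is preserved by tensoring with any object. If there is an algebra map
$T'\to T$, then $T$-nilpotent objects are $T'$-nilpotent of the same length.

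The map $J\otimes X\to X$ is null when $X$ is a $T$-module. Induction on $m$
gives the following standard fact (compare \cite{Bousfield}).

\begin{lem}\label{lem:nil}
Let $X$ be $T$-nilpotent of length $m$. For any map $Y\to X$, the composite
$J^{\otimes m}\otimes Y\to Y\to X$ is null. Hence $Y\to X$ extends over
$W^m\otimes Y$, and $X\to W^m\otimes X$ is split injective. \qed
\end{lem}

For a compact object $M$, finite localization \cite{Miller} gives a cofiber
sequence
$$ \Gamma_M \to \one \to L_M. $$
It is characterized by two properties: $\Gamma_M$ lies in the localizing tensor
ideal generated by $M$, and $M\otimes L_M=0$. In particular
$f^*\Gamma_M\simeq\Gamma_{f^*M}$. There are no nonzero maps from an object
$\Gamma_M\otimes X$ to an object $L_M\otimes Y$.

\subsection*{Categories of comodules}

For $0\le h\le\infty$, consider the sub-Hopf algebroid
$$ B_h=\ZZ_{(p)}[v_1,\dots,v_h], \qquad \Sigma_h=B_h[t_1,\dots,t_h] $$
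of $(BP_*,BP_*BP)$. Let $I=(p,v_1,\dots,v_h)$. Then $G_h=\spec \Sigma_h/I$ is a
group scheme over $\FF_p$, with coproduct
$$ \Delta t_n=\sum_i t_i\otimes t_{n-i}^{p^i} \qquad (t_0=1). $$
When $1\le h<\infty$, the equations $t_1=\dots=t_{h-1}=0$ define a subgroup
$\GG_a\subseteq G_h$.

Let $(B,\Sigma)$ be $(B_h,\Sigma_h)$ or one of its quotients considered below.
We write $\cD(B,\Sigma)$ for its stable category of comodules \cite{Hovey}. This
is the ind-completion of the thick subcategory generated by the shifts of $B$ in
the derived category. Put $\cD_h=\cD(B_h,\Sigma_h)$. For a group scheme $K$ over
$\FF_p$, put $\cD(K)=\cD(\FF_p,\cO(K))$.

The groups of maps from shifts of $\one$ to $X$ are denoted $H^{s,w}(X)$. They
are indexed so that $H^{s,w}(X)=\ext_\Sigma^{s,2w}(B,X)$ when $X$ is a comodule.
A map of Hopf algebroids induces a base change functor $f^*$, and
$H^{s,w}(f_*Y)=H^{s,w}(Y)$. In particular $f_*Y=0$ only if $Y=0$.

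Suppose $h$ is finite. Then $B$ is regular, so the compact objects form the
bounded derived category of finitely generated comodules. Hence $\cD(B,\Sigma)$
has a standard $t$-structure. We write $\cH^s(X)$ for the cohomology comodules
of $X$, and $\cH^{s,w}(X)$ for their parts of weight $w$. We have
$\cH^{s,w}(X)=H^{s,w}(\Sigma\otimes X)$.

Let $V_j$ be the $\GG_a$-module spanned by $1,t_h,\dots,t_h^{p^j-1}$.

\begin{lem}\label{lem:steinberg}
Let $h$ be finite. There are nonzero finite dimensional graded $G_h$-modules
$S_j$ for $j\ge0$, with $S_0=\FF_p$, which have the following properties.
\begin{enumerate}
\item $S_j$ is injective over every closed subgroup scheme of the $j$th
Frobenius kernel of $G_h$.
\item If $h\ge1$, the restriction of $S_j$ to $\GG_a$ has a shift of $V_j$ as a
summand.
\end{enumerate}
\end{lem}

\begin{proof}
The upper triangular matrix $(t_{b-a}^{p^a})_{0\le a\le b\le h}$ embeds $G_h$ in
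$GL_{h+1}$. It identifies $\GG_a$ with a root subgroup, and the grading of $G_h$
is induced by a cocharacter of the diagonal torus. Let $S_j$ be the $j$th
Steinberg module of $GL_{h+1}$, of highest weight $(p^j-1)(h,\dots,1,0)$. It is
injective over the $j$th Frobenius kernel \cite[II.10.2]{Jantzen}, and hence
over the subgroup schemes of that kernel.

Let $\gamma$ be a simple root. The weight spaces whose weights differ from the
highest weight by a multiple of $\gamma$ form a summand for the corresponding
Levi subgroup. As an $SL_2$-module this summand is the simple module
$\mathrm{Sym}^{p^j-1}$ \cite[II.2.11]{Jantzen}, whose restriction to the root
subgroup is $V_j$. All roots are conjugate under the Weyl group, so (2) follows.
\end{proof}

We write $M_j\in\cD_h$ for $S_j$ regarded as a $\Sigma_h$-comodule annihilated
by $I$. It is compact. Its base change to $\cD(G_h)$ has cohomology
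$S_j\otimes\Lambda^*(I/I^2)$.

\subsection*{Tate objects}

Fix $r\ge1$ and put
$$ D=p^r(p-1). $$
Let $K=K_{h,r}$ be the finite subgroup scheme of $G_h$ defined by
$$ t_i^{p^{r+1-i}}=0 \quad (i\le r), \qquad t_i=0 \quad (i>r). $$
For $h\ge r$ it is dual to the algebra generated by the reduced powers
$P^1,\dots,P^{p^{r-1}}$ (doubled Steenrod squares if $p=2$). Let
$\rho^*:\cD_h\to\cD(K)$ be base change, and put
$$ T=T_{h,r}=\rho_*\FF_p. $$
This is the comodule algebra $\cO(G_h)\,\square_{\cO(K)}\,\FF_p$. It is
annihilated by $I$. It has the Poincar\'e series of a polynomial algebra on the
defining equations of $K$, so its augmentation ideal lies in weights at least
$D$. From now on $J$ and $W^m$ are formed from this algebra.

Call a compact object $M\in\cD_h$ \emph{adapted} if $\rho^*M$ is nonzero and lies
in the thick subcategory generated by the shifts of $\cO(K)$. For finite $h$, the
object $M_r$ is adapted by Lemma~\ref{lem:steinberg}. The base change of
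$M_r\in\cD_r$ to $\cD_\infty$ is adapted, because $K_{\infty,r}=K_{r,r}$.

Take a minimal projective resolution $\cdots\to P^{-1}\to P^0$ of the $K$-module
$\FF_p$. Let $P\in\cD(K)$ be the colimit of the finite complexes
$P^{-a}\to\dots\to P^0$.

\begin{lem}\label{lem:adapted}
If $M$ is adapted, then $\rho^*\Gamma_M\simeq P$. If $X$ is $T$-nilpotent, then
the map $X\to X\otimes L_M$ does not depend on the choice of adapted $M$.
\end{lem}

\begin{proof}
The object $\cO(K)\otimes\rho^*M$ is a nonzero sum of shifts of $\cO(K)$. So
$\rho^*M$ and $\cO(K)$ generate the same localizing ideal. This ideal contains
$P$. The cofiber of $P\to\FF_p$ has no cohomology, so its tensor product with
$\cO(K)$ is zero. This proves the first statement.

If $M'$ is also adapted, it follows that
$$ T\otimes\Gamma_M\otimes L_{M'}=\rho_*\rho^*(\Gamma_M\otimes L_{M'})=0, $$
and likewise with $M$ and $M'$ exchanged. Hence $X\otimes L_M$ and
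$X\otimes L_{M'}$ both map by equivalences to $X\otimes L_M\otimes L_{M'}$.
\end{proof}

We write $\Gamma$ and $L$ for $\Gamma_M$ and $L_M$, where $M$ is any adapted
object.

\begin{defn}[{\it Tate object}]
The \emph{Tate object} of a $T$-nilpotent object $X\in\cD_h$ is
$tX=X\otimes L$. The \emph{Tate exponent} $k(h,r)\le\infty$ is the least $k$
such that $p^k$ annihilates $H^{*,*}(tX)$ for every $T$-nilpotent $X$.
\end{defn}

\begin{rmk}\label{rmk:unit}
Any map $\one\to tX$ extends over some $W^m$ by Lemma~\ref{lem:nil}, and then
over $tW^m$. So to prove that $k(h,r)\le k$, it suffices to show that $p^k$
annihilates the unit class in $H^{0,0}(tW^m)$ for every $m$.
\end{rmk}

Now suppose that $1\le h\le r$, and let $\pi^*:\cD_{h-1}\to\cD_h$ be base change.
Put $e=r+1-h$, so that $K\cap\GG_a$ is the $e$th Frobenius kernel of $\GG_a$.

\begin{defn}[{\it Filtered Tate object}]\label{defn:filt}
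Fix $m$. The \emph{filtered Tate object} is the sequence
$$ F^0\leftarrow F^1\leftarrow\dots\leftarrow F^e\leftarrow F^{e+1}=0 $$
in $\cD_{h-1}$ given by
$$ F^j=\pi_*(tW^m\otimes\Gamma_{M_0}\otimes\dots\otimes\Gamma_{M_j}),
\qquad 0\le j\le e. $$
We write $\gr^jF$ for the cofiber of $F^{j+1}\to F^j$.
\end{defn}

Since $T$ is a module over $M_0=B_h/I$, we have $T\otimes L_{M_0}=0$. Therefore
$F^0=\pi_*(tW^m)$.

\section{Statement of results}\label{sec:results}

In this section we state the algebraic results. Their proofs are given in
Section~\ref{sec:proofs}.

We begin with a vanishing line for the fiber of the map to the Tate object. An
object $X\in\cD_h$ has a derived reduction $\FF_p\otimes_{B_h}X$, which is a
complex of graded vector spaces. We say that $X$ is \emph{$(D,c)$-connective} if
the cohomology of this complex lies in bidegrees $(s,w)$ with
$$ w-sD\ge c. $$
The constants $c$ add under tensor product.

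\begin{prop}[{\it Vanishing line}]\label{prop:van}
The cofiber of $\one\to T$ is $(D,D)$-connective. If $X\in\cD_h$ is
$(D,c)$-connective, then
$$ H^{s,w}(T\otimes\Gamma\otimes X)=0
\quad\text{and}\quad H^{s,w}(W^m\otimes\Gamma\otimes X)=0 $$
for all $m$, whenever $w-sD<c-2\min(h,r)D$.
\end{prop}

The next two results describe multiplication by $p$ on the filtered Tate object.

\begin{prop}[{\it Filtration quotients}]\label{prop:layers}
In Definition~\ref{defn:filt}, every comodule $\cH^s(\gr^jF)$ is annihilated by
$p$.
\end{prop}

\begin{prop}[{\it Staircases}]\label{prop:stair}
For every map $x:\one\to F^0$ and every $f\ge0$, the map $p^{e+f}x$ lifts to the
truncation $\tau^{\le-f}F^0$.
\end{prop}

\begin{rmk}
Proposition~\ref{prop:layers} shows that $p^{e+1}$ annihilates each
$\cH^s(F^0)$. Using the two filtrations one after the other would therefore give
the exponent $(e+1)f$ in Proposition~\ref{prop:stair}. Using them simultaneously
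replaces this product by a sum.
\end{rmk}

Together, these propositions allow us to adjoin the generators $t_h$ one at a
time.

\begin{thm}[{\it Adjoining a generator}]\label{thm:step}
For $1\le h\le r$ we have
$$ k(h,r)\le k(h-1,r+1)+r+1+5h. $$
\end{thm}

\begin{cor}\label{cor:tate}
For every $r\ge1$ we have $k(\infty,r)\le4r^2+3r$.
\end{cor}

\section{Proofs of the algebraic results}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:van}]
The reduction of $T$ has cohomology $T\otimes\Lambda^*(I/I^2)$, where the exterior
generators have $s=-1$ and $w\ge0$. So every basis element other than $1$ has
$w-sD\ge D$. This proves the first statement. It follows that $J$ is
$(D,0)$-connective. Since $W^m$ is built from the objects
$T\otimes J^{\otimes i}$, it remains to treat the groups
$$ H^{s,w}(T\otimes\Gamma\otimes X)=H^{s,w}(P\otimes\rho^*X). $$

The May spectral sequence for $H^*(K;\FF_p)$ has generators of degree $1$ and
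weight less than $p^r\le D$. If $p$ is odd it also has generators of degree $2$
and weight less than $p^{r+1}\le2D$. So $H^a(K;\FF_p)$ lies in weights at most
$aD$. By minimality, the generators of $P^{-a}$ lie in weights at least $-aD$.
The top weight of $\cO(K)$ is
$$ \sum_{i=1}^{\min(h,r)}(p^{r+1-i}-1)(p^i-1)\le2\min(h,r)D. $$
Hence the socle of $P^{-a}$ lies in weights at least $-aD-2\min(h,r)D$.

The module $P^{-a}$ is a sum of shifts of $\cO(K)$, so
$$ H^{*,*}(P^{-a}\otimes\rho^*X)\cong
\mathrm{soc}(P^{-a})\otimes\cH^{*,*}(\rho^*X). $$
When $P^{-a}$ is placed in cohomological degree $-a$, these groups lie in the
region $w-sD\ge c-2\min(h,r)D$. The result follows by passing to extensions and
to the colimit over $a$.
\end{proof}

For the next proofs we need a description of $\pi_*$. The quotient of $\Sigma_h$
by $(t_1,\dots,t_{h-1})$ is a Hopf algebroid $(B_h,B_h[t_h])$ in which $t_h$ is
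primitive. Consider the base change functors
$$ \cD_h\xrightarrow{\kappa^*}\cD(B_h,B_h[t_h])\xrightarrow{\iota^*}\cD(\GG_a). $$
The comodule $A=B_h[t_1,\dots,t_{h-1}]$ is both $\pi^*\Sigma_{h-1}$ and
$\kappa_*\one$ (compare \cite[7.1]{Ravenel}). The projection formula gives
\begin{equation}\label{eq:push}
\cH^{s,w}(\pi_*X)=H^{s,w}(A\otimes X)=H^{s,w}(\kappa^*X).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:layers}]
First let $j=e$. Put $C=K\cap\GG_a$, so that $K/C$ is a subgroup scheme of
$G_{h-1}$. Then $\rho^*A=\cO(G_{h-1})$ is a sum of shifts of $\cO(K/C)$. The
cohomology of $\rho^*M_e$ is injective over $C$, by Lemma~\ref{lem:steinberg}.
Therefore $\rho^*(A\otimes M_e)$ is a bounded complex whose cohomology is
injective over $K$, and its tensor product with $\rho^*L$ is zero. It follows
that $A\otimes tW^m\otimes\Gamma_{M_e}=0$. By (\ref{eq:push}), $\gr^eF$ has no
cohomology.

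Now let $j<e$. For $i\ge0$, the cobar differential of $t_h^{p^{i+1}}$ in
$(B_h,B_h[t_h])$ is divisible by $p$. Dividing it by $p$ gives a class $b_i$ of
cohomological degree $2$ and weight $p^{i+1}(p^h-1)$, with
$$ p\,b_i=0. $$
By (\ref{eq:push}), it suffices to show that $b_j$ acts invertibly on
$\kappa^*(\Gamma_{M_j}\otimes L_{M_{j+1}})$. For this we may replace
$\Gamma_{M_j}$ by $M_j$. Put $Q=\iota^*\kappa^*L_{M_{j+1}}$. Since
$\kappa^*M_i=\iota_*S_i$, the projection formula shows that
$S_{j+1}\otimes Q=0$. It also reduces us to proving that
\begin{equation}\label{eq:goal}
(S_j/b_j)\otimes Q=0 \quad\text{in }\cD(\GG_a).
\end{equation}
Here $X/b$ denotes the cofiber of multiplication by $b$.

Let $V_1^{(i)}$ be the span of the powers $t_h^{ap^i}$ with $0\le a<p$. Up to a
unit, and omitting shifts in weight, the reduction of $b_i$ is the class of the
extension
$$ 0\to\FF_p\to V_1^{(i)}\to V_1^{(i)}\to\FF_p\to0 $$
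whose middle map is differentiation with respect to $t_h^{p^i}$. So $\FF_p/b_i$ is
built from two shifts of $V_1^{(i)}$. Hence $\bigotimes_{i\le j}\FF_p/b_i$ is built
from finitely many shifts of $\bigotimes_{i\le j}V_1^{(i)}=V_{j+1}$. We have
$V_{j+1}\otimes Q=0$ by Lemma~\ref{lem:steinberg}(2), and so
\begin{equation}\label{eq:koszul}
\FF_p/b_0\otimes\dots\otimes\FF_p/b_j\otimes Q=0.
\end{equation}

The module $\End(S_j)$ is injective over the $j$th Frobenius kernel of $\GG_a$. Its
cohomology is therefore the cohomology of $\FF_p[t_h^{p^j}]$ with coefficients in
a finite dimensional comodule. In degree $s$ this lies in weights at least
$sp^j(p^h-1)-c$, for some constant $c$. If $i<j$, then $b_i^N$ has degree $2N$ and
weight at most $Np^j(p^h-1)$. So $b_0,\dots,b_{j-1}$ act nilpotently on $S_j$. A
nilpotent self-map with zero cofiber has zero source. Tensoring
(\ref{eq:koszul}) with $S_j$ and applying this $j$ times gives (\ref{eq:goal}).
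\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stair}]
We use Beilinson's $t$-structure on finitely filtered objects
\cite[Appendix]{Beilinson} (see also \cite[\S5.1]{BMS}). A filtered object is
connective if its $j$th quotient lies in cohomological degrees at most $j$, for
every $j$. The heart is the category of cochain complexes of comodules. Write
$F\langle b\rangle$ for the truncation of $F$ to degrees at most $-b$ in this
$t$-structure. Then
$$ \gr^jF\langle b\rangle=\tau^{\le j-b}\gr^jF. $$
Thus $F\langle b\rangle$ is the part of $F$ lying over the staircase $s\le j-b$ in
the $(j,s)$-plane.

The cofiber of $F\langle b+1\rangle\to F\langle b\rangle$ is a shift of an object of
the heart, namely the cochain complex with terms $\cH^{j-b}(\gr^jF)$.
Multiplication by $p$ is zero on this object, by Proposition~\ref{prop:layers}. So
$p$ times any filtered map to $F\langle b\rangle$ lifts to $F\langle b+1\rangle$.

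Regard $\one$ as a filtered object whose only nonzero quotient is in filtration
$0$. It is connective, so $x$ lifts to $F\langle0\rangle$. Therefore $p^{e+f}x$ lifts
to $F\langle e+f\rangle$. All the quotients of this filtered object lie in degrees at
most $-f$. Hence the map from its underlying object to $F^0$ factors through
$\tau^{\le-f}F^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
We mark with a prime the objects associated with the pair $(h-1,r+1)$. In
particular $D'=pD$. Put $k'=k(h-1,r+1)$, which we may assume is finite. Fix $m$, and
let
$$ x\in H^{0,0}(F^0)=H^{0,0}(tW^m) $$
be the unit class. Put $Y=\tau^{\le-6h}F^0$. By Proposition~\ref{prop:stair}, the class
$p^{e+6h}x$ lifts to some $y\in H^{0,0}(Y)$.

We first estimate the connectivity of $Y$. By (\ref{eq:push}) there is an exact
sequence
$$ H^{s,w}(A\otimes W^m)\to\cH^{s,w}(F^0)\to H^{s+1,w}(A\otimes W^m\otimes\Gamma). $$
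The left group vanishes for $w<0$, because $A\otimes W^m$ is a bounded complex of
comodules in nonnegative weights. The comodule $A$ is $(D,0)$-connective, so
Proposition~\ref{prop:van} applies to the right group. We conclude that for $b\ge0$
the comodule $\cH^{-b}(F^0)$ lies in weights $w\ge-(b+2h)D$. If $b\ge6h$, these
weights satisfy
$$ w+bD'\ge(b(p-1)-2h)D\ge(6p-8)hD\ge2hD'. $$
The reduction of $Y$ is computed by a finite Koszul complex, whose generators have
$s=-1$ and $w\ge0$. Therefore $Y$ is $(D',2hD')$-connective.

Proposition~\ref{prop:van}, applied in $\cD_{h-1}$, now gives
$$ H^{0,0}(W'^m\otimes\Gamma'\otimes Y)=0. $$
So $H^{0,0}(W'^m\otimes Y)$ injects into $H^{0,0}(W'^m\otimes L'\otimes Y)$, and is
annihilated by $p^{k'}$. It follows that $p^{k'+e+6h}x$ maps to zero in
$H^{0,0}(W'^m\otimes F^0)$.

The projection $G_h\to G_{h-1}$ carries $K$ into $K'$, so there is an algebra map
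$T'\to\pi_*T$. The object $F^0$ is built from the $\pi_*T$-modules
$\pi_*(T\otimes J^{\otimes i}\otimes L)$ with $0\le i<m$. It is therefore $T'$-nilpotent
of length $m$, and $F^0\to W'^m\otimes F^0$ is split injective. Hence
$p^{k'+e+6h}x=0$. Since $e+6h=r+1+5h$, the theorem follows from
Remark~\ref{rmk:unit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tate}]
When $h=0$ the group $K$ is trivial, so $\rho^*L=0$ and all Tate objects vanish. Thus
$k(0,2r)=0$. Applying Theorem~\ref{thm:step} to the pairs $(h,2r-h)$ gives
$$ k(r,r)\le\sum_{h=1}^r(2r+1+4h)=4r^2+3r. $$

Let $\phi^*:\cD_r\to\cD_\infty$ be base change. It preserves adapted objects, and there
is an algebra map $\phi^*T_{r,r}\to T_{\infty,r}$. Suppose $X\in\cD_\infty$ is
$T_{\infty,r}$-nilpotent. Then $tX$ is $\phi^*T_{r,r}$-nilpotent. As in
Remark~\ref{rmk:unit}, every map $\one\to tX$ extends over $\phi^*(tW^m)$ for some $m$,
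where $tW^m$ is formed in $\cD_r$. So $k(\infty,r)\le k(r,r)$.
\end{proof}

\section{Tate objects and the Adams-Novikov filtration}\label{sec:anss}

In this section we prove Theorem~\ref{thm:main}. We first recall the filtered
sphere
$$ R^w=\tot\bigl(\tau_{\ge2w}(MU_{(p)}^{\wedge\bullet+1})\bigr). $$
This is a commutative algebra in decreasingly filtered spectra, with
$R^w=S^0_{(p)}$ for $w\le0$ and
$$ \pi_{2w-s}(R^w/R^{w+1})=\ext_{BP_*BP}^{s,2w}(BP_*,BP_*). $$
These groups are finitely generated, and they vanish unless $0\le s\le w$. The
spectrum $R^w$ is $w$-connective.

Let $\cS$ be the category of $R$-modules in filtered spectra. For $X\in\cS$ put
$H^{s,w}(X)=\pi_{2w-s}(X^w)$. The structure maps $X^{w+1}\to X^w$ are denoted $\tau$,
and we write $\br X=X/\tau$. There is an exact sequence
\begin{equation}\label{eq:tau}
H^{s+2,w+1}(X)\xrightarrow{\tau}H^{s,w}(X)\to H^{s,w}(\br X).
\end{equation}

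We use the following theorem \cite{GWX}, \cite{Pstragowski}, \cite{GIKR}: the category
of modules over the commutative algebra $\br R$ is symmetric monoidally equivalent to
$\cD_\infty$, by an equivalence that preserves the groups $H^{s,w}$. Thus
$X\mapsto\br X$ is a symmetric monoidal functor $\cS\to\cD_\infty$. Let $u$ be its right
adjoint, the forgetful functor. It preserves compact objects.

\begin{lem}\label{lem:counit}
For $N\in\cD_\infty$, the fiber of the counit $\br{uN}\to N$ is the shift of $N$ by
$(s,w)=(-3,-1)$.
\end{lem}

\begin{proof}
Let $C$ be the cofiber of $\tau$ on the unit filtered spectrum, so that
$\br X=C\otimes X$. The algebra $C\otimes C$ is $S^0$ in filtration $0$, is $S^1$ in
filtration $-1$, and is zero elsewhere. The fiber of the multiplication
$C\otimes C\to C$ lies in a single filtration. Its $C\otimes C$-module structure is
therefore restricted along the multiplication, so as a bimodule it is a shift of $C$.
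Now tensor over $C$ with $N$.
\end{proof}

Fix $r$, let $T=T_{\infty,r}$, and choose an adapted object $M\in\cD_\infty$. Form
$\td J$ and $\td W^m$ in $\cS$ from the commutative algebra $uT$. Put
$\td\Gamma=\Gamma_{uM}$ and $\td L=L_{uM}$. We obtain a tower of cofiber sequences
\begin{equation}\label{eq:tower}
E^m\to\td W^m\to\td W^m\otimes\td L, \qquad E^m=\td W^m\otimes\td\Gamma.
\end{equation}

\begin{lem}\label{lem:lift}
The following statements hold for every $m$.
\begin{enumerate}
\item $H^{*,*}((\td W^m\otimes\td L)/\tau)$ is annihilated by $p^{4r^2+3r}$.
\item $H^{s,w}(E^m)=0$ if $w-sD<-2rD$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:counit}, $\rho^*(\br{uM})$ is an extension of two shifts of $\rho^*M$.
It is nonzero, since the cohomologies of the two shifts have different lowest weights.
So $\br{uM}$ is adapted, and we may take $\Gamma=\td\Gamma/\tau$ and $L=\td L/\tau$.

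In the same way, $\br{uT}$ is an extension of two shifts of $T$. Hence $\td W^m/\tau$ is
$T$-nilpotent, and (1) follows from Corollary~\ref{cor:tate}.

The shift by $(-3,-1)$ increases $w-sD$ by $3D-1\ge D$. So the cofiber of
$\one\to\br{uT}$ is $(D,D)$-connective, and $\td J/\tau$ is $(D,0)$-connective. The
projection formula gives
$$ H^{s,w}(uT\otimes\td J^{\otimes i}\otimes\td\Gamma)
=H^{s,w}(T\otimes(\td J/\tau)^{\otimes i}\otimes\Gamma). $$
Now (2) follows from Proposition~\ref{prop:van}.
\end{proof}

Put $\ell=p+1$. It is well known that $\ell^w-1$ annihilates
$\ext^{s,2w}_{BP_*BP}(BP_*,BP_*)$. The same is true of the tower $\{\br E^m\}$.

\begin{lem}\label{lem:adams}
The integer $\ell^w-1$ annihilates the image of
$H^{s,w}(\br E^{2m})\to H^{s,w}(\br E^m)$.
\end{lem}

\begin{proof}
Multiplication by $\ell$ is a natural automorphism of formal groups over
$\ZZ_{(p)}$-algebras. Graded $BP_*BP$-comodules are quasi-coherent sheaves on the moduli
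stack of such formal groups. We therefore get a natural automorphism $\psi$ of the
identity functor of $\cD_\infty$. Replacing $\psi$ by its inverse if necessary, it acts
by $\ell^w$ on the shifts of $\one$ of weight $w$. By naturality, $\psi_X$ acts by
$\ell^w$ on $H^{s,w}(X)$ for every $X$.

The map $\Gamma\to\one$ induces a bijection $[\Gamma,\Gamma]\to[\Gamma,\one]$, and
$\psi_\one$ is the identity. So $\psi_\Gamma$ is the identity. Write $J_0=\td J/\tau$, and
consider the cofiber sequence
$$ \Gamma\to\br E^m\to\Sigma J_0^{\otimes m}\otimes\Gamma. $$
The self-map $\psi-1$ of $\br E^m$ vanishes on $\Gamma$, so it factors through a map
$\Sigma J_0^{\otimes m}\otimes\Gamma\to\br E^m$. Its composite with $\br E^{2m}\to\br E^m$
then factors through
$$ \Sigma J_0^{\otimes2m}\otimes\Gamma\to\Sigma J_0^{\otimes m}\otimes\Gamma\to\br E^m. $$
This is null by Lemma~\ref{lem:nil}, since $\br E^m$ is $\br{uT}$-nilpotent of length $m$.
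\end{proof}

Put
$$ N=2r+2, \qquad \lambda(w)=\prod_{i=0}^{N-1}(\ell^{w+i}-1). $$

\begin{cor}\label{cor:adams}
If $s\ge0$ and $1\le w\le D$, then $\lambda(w)$ annihilates the image of
$$ H^{s,w}(E^{2^Nm})\to H^{s,w}(E^m). $$
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:adams} and the exact sequence (\ref{eq:tau}) $N$ times. This shows
that $\lambda(w)$ times any element of the image comes from $H^{s+2N,w+N}(E^m)$. That group
is zero by Lemma~\ref{lem:lift}(2), because
$$ w+N-(s+2N)D\le D-ND<-2rD. \qedhere $$
\end{proof}

Finally, we need to know that the tower $\{\td W^m\}$ detects the stable stems. For
$a\ge1$, let $R_a$ be the quotient of $R$ by the $R$-module $w\mapsto R^{\max(w,a+1)}$.
Put $X_a=R_a/(p^a,\tau^a)$. Then
\begin{equation}\label{eq:Xa}
X_a^w=(R^w/R^{a+1})/p^a \qquad (1\le w\le a).
\end{equation}

\begin{lem}\label{lem:detect}
The map $R\to X_a$ extends over $\td W^m$ for some $m$, and $H^{2,1}(X_a)=0$.
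\end{lem}

\begin{proof}
The object $X_a$ is built from $a$ shifts of $u(\br R_a/p^a)$, and
$H^{*,*}(\br R_a/p^a)$ is finite. Filter the graded $\br R$-module $\br R_a/p^a$ by weight.
A module concentrated in one weight is just a module over the weight zero part
$H\ZZ_{(p)}$ of $\br R$. So $\br R_a/p^a$ is built from finitely many shifts of the unique
object whose groups $H^{*,*}$ consist of one copy of $\FF_p$ in bidegree $(0,0)$. That
object is the $T$-module $\rho_*\cO(K)$. Hence $X_a$ is $uT$-nilpotent, and
Lemma~\ref{lem:nil} applies.

The second statement follows from (\ref{eq:Xa}), since $R^1/R^{a+1}$ is $1$-connective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha\in\pi_n(S^0_{(p)})$, where $0<n\le p^r$. Put $w=\lceil n/2\rceil$ and $s=2w-n$.
Then $s\ge0$ and $1\le w\le D$. The spectrum $R^0/R^w$ has no homotopy above degree
$2w-2<n$, so $\alpha$ lifts to a class $\td\alpha\in H^{s,w}(R)$.

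Let $a>n$, and choose $m$ as in Lemma~\ref{lem:detect}. Put
$$ k=4r^2+3r, \qquad m_1=2^Nm, \qquad m_2=2^Nm_1. $$

We first lift a multiple of the unit to $E^{m_1}$, up to an error divisible by $\tau$. Let
$x$ be the unit class in $H^{0,0}(\td W^{m_2}\otimes\td L)$. By Lemma~\ref{lem:lift}(1) and
(\ref{eq:tau}),
$$ p^kx=\tau y \quad\text{for some } y\in H^{2,1}(\td W^{m_2}\otimes\td L). $$
The boundary of $y$ in (\ref{eq:tower}) lies in $H^{3,1}(E^{m_2})$. By
Corollary~\ref{cor:adams}, the image of $\lambda(1)y$ at stage $m_1$ has zero boundary. It
therefore comes from a class $z\in H^{2,1}(\td W^{m_1})$. The class
$$ \lambda(1)p^k-\tau z\in H^{0,0}(\td W^{m_1}) $$
maps to zero in $H^{0,0}(\td W^{m_1}\otimes\td L)$, so it lifts to some
$g\in H^{0,0}(E^{m_1})$.

Now apply Corollary~\ref{cor:adams} to the product $\td\alpha g\in H^{s,w}(E^{m_1})$. It
shows that $\lambda(w)\td\alpha g$ maps to zero under
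$$ E^{m_1}\to E^m\to\td W^m\to X_a. $$
The class $z$ maps to zero in $X_a$, by Lemma~\ref{lem:detect}. Hence
$\lambda(w)\lambda(1)p^k\td\alpha$ maps to zero in $H^{s,w}(X_a)$. Since $R^{a+1}$ is
$(a+1)$-connective, (\ref{eq:Xa}) shows that this class is divisible by $p^a$ in
$\pi_n(R^w)$. As $a$ is arbitrary and $\pi_n^S$ is finite, we conclude that
$$ \lambda(w)\lambda(1)p^k\alpha=0. $$

It remains to estimate valuations. For $j\ge1$ we have $\nu_p(\ell^j-1)\le\nu_p(j)+2$. The
valuation of a product of $N$ consecutive positive integers is at most $\nu_p(N!)\le N$
plus the largest valuation of a factor. Also $w+N\le p^{r+2}$. Therefore
$$ \nu_p(\lambda(1))\le3N, \qquad \nu_p(\lambda(w))\le3N+r+2. $$
It follows that
$$ e_p(n)\le k+6N+r+2=4r^2+16r+14<4(r+2)^2. \qedhere $$
\end{proof}

\section{Some consequences}\label{sec:apps}

Induction on the number of cells extends Theorem~\ref{thm:main} to finite complexes.

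\begin{cor}
Let $X$ be a finite spectrum with $c$ cells. For large $n$, the $p$-component of
$\pi_n(X)$ has exponent at most $p^{(4c+o(1))(\log_pn)^2}$. \qed
\end{cor}

The bound of Theorem~\ref{thm:main} is uniform in $p$, so we may also consider all primes
at once.

\begin{cor}\label{cor:integral}
There is a constant $C$ such that the exponent of $\pi_n^S$ is at most $\exp(C\sqrt n)$ for
every $n>0$.
\end{cor}

\begin{proof}
Suppose first that $p>\sqrt n+2$. Then $p$ is odd and $n<2p(p-1)-2$, so the $p$-component
of $\pi_n^S$ is that of the image of $J$ \cite[Ch.~4]{Ravenel}. It has order at most
$p(n+1)$, and it is zero unless $p-1$ divides $n+1$. The number of divisors of $n+1$ is
$n^{o(1)}$. So these primes contribute $n^{o(1)}$ to the logarithm of the exponent.

By Theorem~\ref{thm:main}, the remaining primes contribute at most
$$ \sum_{p\le\sqrt n+2}4(\log_pn+3)^2\log p. $$
The terms with $p\le n^{1/3}$ have sum $O(n^{1/3}\log^2n)$. In the other terms
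$\log_pn\le3$, so their sum is $O(\sqrt n)$ by Chebyshev's estimate.
\end{proof}

For $n\ge5$, Kervaire and Milnor \cite{KervaireMilnor} showed that the group
$\Theta_n/bP_{n+1}$ is a subquotient of $\pi_n^S$, and that $bP_{n+1}=0$ when $n$ is even.
This gives the following geometric statement.

\begin{cor}
For each $n\ge5$ there is a positive integer $q\le\exp(C\sqrt n)$ such that the connected sum
of $q$ copies of any homotopy $n$-sphere bounds a parallelizable manifold. If $n$ is even,
this connected sum is diffeomorphic to the standard sphere. \qed
\end{cor}

\end{document}
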